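\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\parskip=\medskipamount
\def\ve{\varepsilon}
\def\F{\mathbb F}
\def\PP{\mathbb P}
\DeclareMathOperator{\tr}{tr}
\begin{document}

\title[A square-root saving for hyperbolas]{A SQUARE-ROOT SAVING IN THE MODULAR SZEMER\'EDI--TROTTER THEOREM FOR HYPERBOLAS\\ \ \\
UN GAIN EN RACINE CARR\'EE DANS LE TH\'EOR\`EME DE SZEMER\'EDI--TROTTER MODULAIRE POUR LES HYPERBOLES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the best exponent in Bourgain's incidence theorem for hyperbolas over $\F_p$ when its non-concentration parameter is small. For larger families we obtain the Szemer\'edi--Trotter and Pach--Sharir exponents.

\medskip\noindent\textsc{R\'esum\'e.}
Nous d\'eterminons l'exposant optimal dans le th\'eor\`eme d'incidence de Bourgain lorsque le param\`etre de non-concentration est petit. Pour des familles plus grandes, nous obtenons les exposants de Szemer\'edi--Trotter et de Pach--Sharir.
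\end{abstract}
\maketitle

\section*{Version fran\c caise abr\'eg\'ee}

Soient $A\subset\F_p$ et $S\subset SL_2(p)$, avec $|A|\le|S|^r$. Supposons que chaque point du plan, sur la cl\^oture alg\'ebrique et \`a l'infini compris, appartienne \`a au plus $M$ des hyperboles $y=gx$, $g\in S$. Le nombre d'incidences avec $A\times A$ s'\'ecarte alors de sa valeur moyenne d'au plus
$$|A|\big(\sqrt{6M|S|}+C|S|^{1-c/r^4}\big).$$
Le premier terme a le bon ordre de grandeur, et le second ne peut \^etre supprim\'e. La preuve repose sur une descente portant sur les parties presque invariantes de $SL_2$, suivie d'un argument de presque orthogonalit\'e.

\section{Introduction and statement of the results}

For $S\subset SL_2(p)$ and $A,B\subset\PP^1(\F_p)$, put $N=|S|$ and
$$I(A,B,S)=|\{(x,y,g)\in A\times B\times S:\ gx=y\}|.$$
For $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, the equation $gx=y$ defines the hyperbola $cxy-ax+dy-b=0$. Bourgain \cite{B} proved that $I(A,A,S)<|A|^{1-\delta}N$, with $\delta=\delta(\ve,r)>0$, for large $A\subset\F_p$ such that
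\begin{equation}\label{hyp}
|A|<p^{1-\ve},\qquad |A|<N^r,\qquad |S\cap gH|<N^{1-\ve}
\end{equation}
for all cosets $gH$ of proper subgroups. His argument gives a $\delta$ that is exponentially small in $r/\ve$. Explicit versions and generalisations are in \cite{MMS,Mu,JZ}.

Other bounds come from point-line incidences. If $|A|,|B|\le n$, those of \cite{RW,WW} have main term $n^{7/5}N^{4/5}$. Applying Lewko's Szemer\'edi--Trotter theorem \cite{L} after fixing one incidence, as in \cite{Z} (and \cite{MW} for general curves), gives $n^{3/2}N^{3/4}$. Both are trivial for $N\le n^2$.

Let $k=\overline{\F}_p$, $\PP=\PP^1(k)$ and $G=SL_2(k)$. We call the sets
$$\Sigma_{\xi,\zeta}=\{g\in G:\ g\xi=\zeta\}\qquad(\xi,\zeta\in\PP)$$
\emph{Borel cosets}, and put $M=\max|S\cap\Sigma_{\xi,\zeta}|$. Note that $M\le\max|S\cap gH|$. The letters $c,C$ denote positive absolute constants. Implied constants are absolute unless indicated.

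\begin{proposition}\label{P1}
If $r\ge1$ and $|A|,|B|\le N^r$, then
\begin{equation}\label{main}
\Big|I(A,B,S)-\frac{|A||B|N}{p+1}\Big|\le\sqrt{|A||B|}\,\Big(\sqrt{6MN}+CN^{1-c/r^4}\Big).
\end{equation}
In particular, \eqref{hyp} implies
\begin{equation}\label{delta}
I(A,A,S)\ll|A|^{1-\delta}N,\qquad \delta=\min\Big(\frac{\ve}{2r},\frac c{r^5}\Big).
\end{equation}
\end{proposition}

With no hypothesis on cosets, the incidences reduce to incidences with lines.

\begin{proposition}\label{P2}
Let $r\ge1$ and $|A|,|B|\le n\le N^r$. There are subsets $A_\xi\subset A$, $B_\zeta\subset B$ and $S_{\xi,\zeta}\subset S\cap\Sigma_{\xi,\zeta}$ $(\xi,\zeta\in\PP)$, each of the three families covering any element at most twice, such that all but
$$O\big(nN(N^{-c/r^4}+(n/p)^{1/3})\big)$$
incidences lie in some $A_\xi\times B_\zeta\times S_{\xi,\zeta}$. Moreover, whenever $|A|,|B|\le n$ and $N\le\min(p,n^{1+c})$,
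\begin{equation}\label{ST}
I(A,B,S)\ll n^{4/3}N^{2/3}.
\end{equation}
\end{proposition}

The exponents in \eqref{ST} are those of the usual grid examples for lines, and cannot be improved. For larger families we reach the exponents of Pach and Sharir \cite{PS}, which were known over $\mathbb C$ \cite{SoT}. Over $\mathbb R$ more is known \cite{SS}.

\begin{proposition}\label{P3}
If $|A|,|B|\le n$, then
$$I(A,B,S)\ll n^{6/5}N^{4/5}+N+nN(n/p)^{1/3}.$$
\end{proposition}

The last result shows that \eqref{delta} is optimal for $\ve\le c/r^4$. It also shows that the square-root law suggested by \eqref{main} is false without the second term.

\begin{proposition}\label{P4}
{\rm(a)} For $0<\ve<\frac12$ and $r>1$, there are arbitrarily large $A,S$ satisfying \eqref{hyp} with $I(A,A,S)\gg_{\ve,r}|A|^{1-\ve/(2r)}N$.

{\rm(b)} There are arbitrarily large $A,S$, with $|A|\le N^3$ and $p$ as large as we wish in terms of $N$, such that $I(A,A,S)\ge N^c|A|\sqrt{MN}$.
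\end{proposition}

We do not know whether $c/r^4$ in \eqref{main} can be replaced by an absolute constant, which would give $\delta\gg\ve/r$ for all $\ve$ and $r$. This is close to the conjecture that all Cayley graphs of $SL_2(p)$ are uniform expanders, known only outside a sparse set of primes (see \cite{BB}). Lemma \ref{gap}(b) below is what our method gives in that direction.

The main new step is the descent in \S3. Its use of traces and conjugation goes back to Helfgott \cite{H}, and the self-intersections of a set are a familiar tool from work of Katz--Koester and Schoen--Shkredov. The argument of \S4 is of Cotlar--Stein type. In \S6 we adapt the interpolation of \cite{L} and follow it by a multiplicity estimate of the kind used in transcendence theory. The idea of using class field towers in \S7 comes from the recent counterexamples to the unit distance and sum-product conjectures \cite{A,BSSZ}.

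\section{Preliminaries}

We may assume that $p$ is large. Three known results are used.

\noindent(L) \cite[Theorem 1]{L}; see also \cite{MX}. The number of incidences between $m$ points and $l$ lines in $k^2$ is $O((ml)^{2/3}+m+l+ml/p)$.

\noindent(R) \cite{R}. Given $m\le p$ points of $\PP^3(k)$, at most $s$ of them collinear, and $l\ge m$ planes, the number of incidences is $O(l\sqrt m+ls)$.

\noindent(BG) \cite{BG}, in the form of \cite[(15)]{B} together with the Frobenius bound on dimensions of representations. Let $\gamma>0$, let $p$ be large in terms of $\gamma$, and let $\nu$ be a symmetric probability measure on $SL_2(p)$ giving mass less than $p^{-\gamma}$ to every coset of a proper subgroup. Then $\nu$ has norm at most $p^{-c(\gamma)}$, with $c(\gamma)>0$, in every unitary representation without invariant vectors.

By Dickson's classification, a proper subgroup of $SL_2(p)$ has an orbit of size at most $60$ in $\PP$. So each of its cosets is covered by $60$ Borel cosets.

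A \emph{line} in $G$ is a nonempty intersection of $G$ with a two-dimensional space of matrices. Elements $a\ne\pm b$ of $G$ lie on a unique line $\ell(a,b)$. Every line has the form $g_1Hg_2$, where $H$ is the diagonal group or the group $\{\pm\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)\}$. In particular it lies in a Borel coset. The map $G\to\PP^3(k)$ is two-to-one onto its image, which only affects constants.

\begin{lemma}\label{beck}
Let $D\subset G$, $|D|\le n\le p$, have at most $\kappa n$ elements in each Borel coset, and let $J\ge1$. The number of $(a,b)\in D^2$ with $a=\pm b$ or $|D\cap\ell(a,b)|>J$ is $O((\kappa+1/J)n^2)$.
\end{lemma}

\begin{proof}
There are at most $\kappa n^2$ pairs with $a=\pm b$. Project $\PP^3$ generically to a plane. By (L), at most $O(n^2/j^3+n/j)$ of the lines $\ell(a,b)$ contain $j$ or more elements of $D$. Multiply by $j^2$ and sum over dyadic $j$ between $J/2$ and $\kappa n$.
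\end{proof}

\begin{lemma}\label{trace}
Let $E\subset G$, $|E|=n\le p$. One can assign to each $b\in E$ a set $\Sigma(b)$, either empty or a Borel coset, with the following property. If
$$\mathcal P=\{(a,b)\in E^2:\ a\notin\Sigma(b),\ b\notin\Sigma(a)\}$$
and $m(\lambda)$ counts the $(a,b)\in\mathcal P$ with $\tr(a^{-1}b)=\lambda$, then $\sum_\lambda m(\lambda)^2\ll n^{7/2}$.
\end{lemma}

\begin{proof}
Remove successively from $E$ any line containing more than $\sqrt n$ of the remaining elements. At most $\sqrt n$ lines are removed. Let $E_0$ be what is left, and put $\Sigma(b)=\emptyset$ for $b\in E_0$.

On a removed line $g_1Hg_2$, write $b=g_1hg_2$ and $z=g_2a^{-1}g_1$. Then $\tr(a^{-1}b)=\tr(zh)$ equals $z_{11}s+z_{22}/s$ or $\pm(\tr z+z_{21}s)$, according to the type of $H$. As a function of $h$, it takes each value at most twice unless $z_{11}=0$, respectively $z_{21}=0$. The exceptional $a$ form a Borel coset, which we take as $\Sigma(b)$ for the $b$ removed with this line. Since $\tr(a^{-1}b)$ is symmetric, pairs outside $E_0^2$ contribute at most $4n^{3/2}$ to each $m(\lambda)$, and at most $n^2$ in total. This is acceptable.

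Let $\langle\,,\rangle$ be the nondegenerate bilinear form defined by
$$\det(a+v)=\det a+\langle a,v\rangle+\det v.$$
On $G$ it equals $\tr(a^{-1}b)$. By Cauchy--Schwarz, it remains to show that there are $O(n^{5/2})$ triples $(a,b,b')\in E_0^3$ with $\langle a,v\rangle=0$, where $v=b-b'$. We may assume $v\ne0$ and $a\neq\pm b$. Note that $\langle b,v\rangle=\det v$.

If $\det v\ne0$, then $b$ and the class $[v]\in\PP^3$ determine $b'$. So each plane $v^\perp$ arises from at most $n$ pairs $(b,b')$. Counted with multiplicity, these planes can be split into $n$ families of at most $n$ distinct planes. By (R), each family gives $O(n^{3/2})$ incidences.

If $\det v=0$, then $[v]$ lies on the projective line $\{a,b\}^\perp$ and on the quadric $\det=0$. The line is not contained in the quadric, for otherwise it would equal its own orthogonal complement, which contains $a$. So $(a,b)$ leaves two choices of $[v]$, and then at most $\sqrt n$ choices of $b'$.
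\end{proof}

\section{A substitute for the flattening lemma}

A finitely supported probability measure $\mu$ on $G$ is \emph{$K$-spread} if it gives mass at most $1/K$ to every Borel coset. This property survives inversion, $\mu\mapsto\check\mu$, and convolution with any probability measure. Fix such a $\mu$, with $K\ge2$. For finite $E\subset G$ and $w\in G$, put
$$e(E)=\sum_g\mu(g)|E\cap gE|,\qquad\alpha(E)=\frac{e(E)}{|E|},\qquad E_w=\{a\in E:aw\in E\}.$$
Since $E_w\cap gE_w=(E\cap gE)_w$, Cauchy--Schwarz gives
\begin{equation}\label{square}
\sum_w|E_w|=|E|^2,\qquad\sum_we(E_w)\ge e(E)^2.
\end{equation}

\begin{lemma}\label{descent}
There is an absolute constant $C_0\ge4$ with the following property. Suppose that $|E|=n\le p$, $\alpha=\alpha(E)\ge C_0K^{-1/8}$, and that $V,W>0$ satisfy $VW\ge(C_0/\alpha)^{12}n^{3/2}$. Then some nonempty $E'\subset E$ has
$$|E'|<V,\ \ \alpha(E')\ge\alpha^2/4\qquad\text{or}\qquad|E'|<W,\ \ \alpha(E')\ge\alpha^4/8.$$
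\end{lemma}

\begin{proof}
Suppose not, and put $\kappa=K^{-1/2}\le(\alpha/C_0)^4$. Let $\mathcal W=\{w:|E_w|\ge V\}$. By \eqref{square}, $\sum_{w\in\mathcal W}e(E_w)\ge\frac34\alpha^2n^2$.

For $w\in\mathcal W$, remove successively from $E_w$ any Borel coset containing more than $\kappa|E_w|$ of the remaining elements, and call the result $D_w$. At most $1/\kappa$ cosets are removed. For each of them,
$$\sum_g\mu(g)|E_w\cap g\Sigma_{\xi,\zeta}|=\sum_{a\in E_w}\mu\{g:g\zeta=a\xi\}\le|E_w|/K,$$
and likewise with $g^{-1}$. Thus $e(D_w)\ge e(E_w)-2\kappa|E_w|$, and
$$\sum_{w\in\mathcal W}e(D_w)\ge\tfrac12\alpha^2n^2.$$

Give each triple $(w,a,b)$ with $w\in\mathcal W$ and $a,b\in D_w$ the weight $\omega_w=1/(n^2|E_w|)$. The total weight is at most $1$. Write
$$u=a^{-1}b,\qquad h=ba^{-1}=aua^{-1},\qquad D_{w,u}=(D_w)_u.$$
There are $|D_{w,u}|$ triples with given $w$ and $u$. By \eqref{square} and Cauchy--Schwarz,
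$$\sum_{w,u}\omega_we(D_{w,u})\ge\sum_w\omega_we(D_w)^2\ge\alpha^4/4.$$
By our supposition, the terms with $|D_{w,u}|<W$ contribute at most $\alpha^4/8$. So the triples with $|D_{w,u}|\ge W$ have weight at least $\alpha^4/8$.

Let $\mathcal P$ and $m$ be given by Lemma \ref{trace} for $E$. From these triples discard those with $a=\pm b$ or $|D_w\cap\ell(a,b)|>J$, and those for which $(a,b)$ or $(aw,bw)$ lies outside $\mathcal P$. A Borel coset contains at most $\kappa|E_w|$ elements of $D_w$. Together with Lemma \ref{beck}, this shows that the discarded weight is $O(\kappa+1/J)$. Take $J=C\alpha^{-4}$ with $C$ large. If $C_0$ is large, the set $\Omega$ of remaining triples has weight at least $\alpha^4/16$.

Let $\rho(h)$ count the $(a,b)\in\mathcal P$ with $ba^{-1}=h$, so that $m(\lambda)=\sum_{\tr h=\lambda}\rho(h)$. Given $(a,b)$, at most $\rho(h)$ values of $w$ have $(aw,bw)\in\mathcal P$. Therefore
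\begin{equation}\label{first}
\sum_\Omega\omega_w\frac{m(\tr h)}{\rho(h)}\le\frac1{n^2V}\sum_\lambda m(\lambda)^2\ll\frac{n^{3/2}}V.
\end{equation}

Next fix $w$ and $u\neq\pm1$. If $aua^{-1}=a'ua'^{-1}$, then $a^{-1}a'$ commutes with $u$, so it lies in the span of $1$ and $u$. This means $a'\in\ell(a,au)$. Hence each $h$ comes from at most $J$ triples of $\Omega$ with this $w$ and $u$. All these $h$ have the same trace, so $\rho(h)/m(\tr h)$ sums over those triples to at most $J\le J|D_{w,u}|/W$. Consequently
\begin{equation}\label{second}
\sum_\Omega\omega_w\frac{\rho(h)}{m(\tr h)}\le\frac JW.
\end{equation}
By Cauchy--Schwarz, \eqref{first} and \eqref{second} give $\alpha^8\ll Jn^{3/2}/(VW)$. This is a contradiction if $C_0$ is large.
\end{proof}

Write $T_\mu f(x)=\sum_g\mu(g)f(g^{-1}x)$, and put $\theta=15/4$. Norms of functions are $\ell^2$-norms, and $\ell^2_0$ denotes the functions of sum zero on $\PP^1(\F_p)$.

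\begin{lemma}\label{gap}
There are positive absolute constants $c_1,C_1,K_0$ such that the following hold for every $K$-spread $\mu$.

{\rm(a)} Let $r\ge1$, and let $f,f'$ be supported on a set $X\subset\PP$ with $|X|\le\min(K^r,\frac12p^{1/3})$. Then
$$|\langle T_\mu f,f'\rangle|\le C_1K^{-c_1/r^\theta}\|f\|\|f'\|.$$

{\rm(b)} If $\mu$ is supported on $SL_2(p)$ and $K\ge K_0$, its norm on $\ell_0^2$, or in any unitary representation without invariant vectors, is at most
$$\exp\big(-c(\log K)^5/(\log p)^4\big).$$
\end{lemma}

\begin{proof}
(a) For nonempty $E\subset G$ put
$$t(E)=\log(C_0/\alpha(E)),\qquad s(E)=\max(\log|E|,\tfrac14\log K).$$
We show by induction on $n=|E|\le p$ that
\begin{equation}\label{induct}
t(E)s(E)^\theta\ge\frac{4^{-\theta}}{1200}(\log K)^{\theta+1}.
\end{equation}
This is clear if $t(E)\ge\frac1{1200}\log K$. Otherwise, the trivial bound $\alpha(E)\le n/K$ gives $n\ge K^{1/2}$, and so $(C_0/\alpha(E))^{12}\le K^{1/100}\le n^{1/50}$. The number $\lambda=2^{-1/\theta}$ satisfies $\lambda+\lambda^2>1.52$ and $\lambda^2>\frac12$. Apply Lemma \ref{descent} with $V=n^\lambda$ and $W=n^{\lambda^2}$. For $j=1$ or $j=2$ we obtain a smaller set $E'$ with $t(E')\le2^jt(E)$ and $s(E')\le\lambda^js(E)$. So \eqref{induct} for $E'$ implies it for $E$.

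Now let $Y\subset X$, $|Y|=n\geq1$, and $\beta=n^{-1}\sum_g\mu(g)|Y\cap gY|$. We claim that $\beta\ll K^{-c/r^\theta}$. As $\beta\le n/K$, we may assume $n\ge\max(3,K^{1/2})$. Put $E=\{a\in G:a0,a1,a\infty\in Y\}$. Then $|E|\le2n^3\le\min(p,K^{4r})$, and $|E\cap gE|\ge2(|Y\cap gY|^3-3n^2)$. By H\"older's inequality, $\beta^3\le\alpha(E)+3/n$. The claim follows from \eqref{induct}.

Finally let $\|f\|=\|f'\|=1$ and $F=\max(|f|,|f'|)$. Summing the claim over the level sets of $F^2$ gives
$$\sum_{g,x}\mu(g)\min\big(F(x)^2,F(g^{-1}x)^2\big)\ll K^{-c/r^\theta}.$$
The same sum with $\max$ in place of $\min$ is at most $4$. Cauchy--Schwarz gives (a).

(b) Since $\theta<4$, we can fix an absolute $r\ge6$ with
$$L=\lceil2r^{\theta+1}/c_1\rceil\le(r/3)^5.$$
Let $\nu$ be symmetric and $K$-spread, where $K\ge K_0$ and $K^r\le\frac12p^{1/3}$. Split a probability vector $f$ on $\PP$ at height $K^{-r}$. The upper part has support of size at most $K^r$, and the lower part has norm at most $K^{-r/2}$. If $K_0$ is large, (a) applied to $\nu*\nu$ yields
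$$\|T_\nu f\|\le K^{-c_1/(4r^\theta)}\|f\|+K^{-r/2},$$
where the coefficient of $\|f\|$ is at most $\frac12$. Starting from a point mass, we get $\|T_\nu^Lf\|\le3K^{-r/2}\le K^{-r/3}$. Thus the convolution power $\nu^{(L)}$ is $K^{r/3}$-spread.

Begin with $\nu=\check\mu*\mu$, and repeat this until $K_j=K^{(r/3)^j}$ satisfies $K_j^r>\frac12p^{1/3}$. Then (BG) applies to $\nu^{(L^j)}$ with an absolute $\gamma$, so the norm of $\mu$ is at most $p^{-c/L^j}$. No measure on $SL_2(p)$ is more than $(p+1)$-spread. Hence
$$L^j\le(\log K_j/\log K)^5\ll(\log p/\log K)^5.\qedhere$$
\end{proof}

Part (b) needs no lower bound for $N$ in terms of $|A|$. It also shows that every connected Cayley graph of $SL_2(p)$ has diameter $O((\log p)^5)$, whereas the growth theorem of \cite{RS} gives an exponent above $20$. Indeed, by escape from subvarieties \cite{H}, a ball of bounded radius contains at least $3K_0$ elements of which any four are linearly independent. The uniform measure on them is $K_0$-spread.

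\section{Proof of Proposition \ref{P1}}

We may assume $N$ is large. Put $\kappa=N^{-1/5}$. Call a probability measure $\sigma$ \emph{regular} if each $\sigma(\Sigma_{\xi,\zeta})$ is either $1$ or at most $\kappa$. In the first case $(\xi,\zeta)$ is a \emph{pin} of $\sigma$, with source $\xi$ and target $\zeta$. The pins form a partial bijection of $\PP$.

The matrix $(\sigma(\Sigma_{\xi,\zeta}))$ is doubly stochastic, and convolution corresponds to multiplication of these matrices. It follows that convolutions and inverses of regular measures are regular, and that their pins are obtained by composing and inverting the partial bijections.

Any $S'\subset S$ with $|S'|\ge\kappa N$ contains a nonempty set whose uniform measure is regular and has at most two pins. To find it, replace $S'$ by $S'\cap\Sigma_{\xi,\zeta}$ as long as some Borel coset contains a proportion of $S'$ strictly between $\kappa$ and $1$. Each step creates a new pin. A set with three pins has at most two elements, and $\kappa^4N>2$, so the process stops within two steps at a set as required.

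We therefore have a partition $S=S_0\cup\bigcup_{i\ge1}S_i$ with $|S_0|<\kappa N$, in which the uniform measure $\sigma_i$ on each $S_i$, $i\geq1$, is regular with at most two pins. Put
$$w_i=|S_i|/N,\qquad T_i=T_{\sigma_i},\qquad\tau=M/N.$$

If $2N^r\le\frac12p^{1/3}$, let $\mathcal H=\ell^2(A\cup B)$. Otherwise $p\le N^{4r}$, and we let $\mathcal H=\ell_0^2$. A regular measure without pins is $N^{1/5}$-spread. By the appropriate part of Lemma \ref{gap}, its compression to $\mathcal H$ has norm at most
$$\eta=\min(1,CN^{-c/r^4}).$$
Let $R_i$ be the compression of $T_i$ to $\mathcal H$. A \emph{word} is a product of operators $R_i$ and $R_i^*$, and its pins are those of the corresponding convolution. Every word has norm at most $1$, and
\begin{equation}\label{nopin}
\text{a word without pins has norm at most }\eta.
\end{equation}
This is immediate when $\mathcal H=\ell_0^2$, which is invariant. In the other case the word has nonnegative entries, bounded by those of the compressed convolution.

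Consider first a combination $Z$, with nonnegative coefficients of sum $z$, of words that have exactly one pin. Let $z(\xi,\zeta)$ be the total coefficient of the words with pin $(\xi,\zeta)$. We claim that
\begin{equation}\label{onepin}
\|Z\|^2\le\sum_{\xi,\zeta}z(\xi,\zeta)^2+2\eta z^2.
\end{equation}
Write $Z=\sum Z_\zeta$ according to the target. If two words $U,U'$ have different targets, then $U^*U'$ has no pin. So $\|Z^*Z\|\le\sum\|Z_\zeta\|^2+\eta z^2$ by \eqref{nopin}. In the same way, grouping by sources,
$$\|Z_\zeta Z_\zeta^*\|\le\sum_\xi z(\xi,\zeta)^2+\eta\Big(\sum_\xi z(\xi,\zeta)\Big)^2.$$
This proves \eqref{onepin}.

Now take any set of indices, of total weight $w$. Let $Q(\xi,\zeta)$ be the total weight of those having the pin $(\xi,\zeta)$. The entries of $Q$ are at most $\tau$ and sum to at most $2w$. Hence $QQ^t$ and $Q^tQ$ have Hilbert--Schmidt norm at most $2\tau w$. For the words with exactly one pin in $\sum w_iw_jR_i^*R_j$, the matrix $z(\cdot,\cdot)$ is bounded entrywise by $QQ^t$. By \eqref{nopin} and \eqref{onepin}, the words with at most one pin therefore contribute an operator of norm at most
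\begin{equation}\label{low}
2\tau w+3\sqrt\eta\,w^2.
\end{equation}
The same bound holds for $\sum w_iw_jR_iR_j^*$.

Let $R=\sum_{i\ge1} w_iR_i$. For a two-element set $Y\subset\PP$, let $R_Y$ be the part of this sum over the indices whose set of targets is $Y$, and let $w_Y$ be its weight. The words with two pins in $R^*R$ add up to $\sum_YR_Y^*R_Y$. Thus
$$\|R\|^2\le\sum_Y\|R_Y\|^2+2\tau+3\sqrt\eta.$$
In $R_YR_Y^*$, a word $R_iR_j^*$ has two pins only if $i$ and $j$ also have the same sources. Given $i$, this leaves two possibilities for the pins of $j$, so these $j$ have weight at most $2\tau$. With \eqref{low} we obtain $\|R_Y\|^2\le4\tau w_Y+3\sqrt\eta\,w_Y^2$. Summing over $Y$ gives
$$\|R\|^2\le6\tau+6\sqrt\eta.$$

If $\mathcal H=\ell^2_0$, apply this to the projections of $1_A$ and $1_B$. The left side of \eqref{main} is then at most $N(\|R\|+\kappa)\sqrt{|A||B|}$. If $\mathcal H=\ell^2(A\cup B)$, this quantity bounds $I(A,B,S)$ itself, while $|A||B|N/(p+1)\le\sqrt{|A||B|}$. In both cases \eqref{main} follows.

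Finally, \eqref{hyp} gives $|A|/p\le|A|^{-\ve}$, $\tau\le N^{-\ve}$ and $N\ge|A|^{1/r}$, which yields \eqref{delta}. \qed

\section{Proof of Proposition \ref{P2}}

We keep the partition of \S4, and put $\lambda=(\eta+n/p)^{1/3}$. If $\check\sigma_l*\sigma_j*\check\sigma_i$ has no pin, then for either choice of $\mathcal H$,
\begin{equation}\label{path}
\langle T_jT_i^*1_B,T_l1_A\rangle\le\lambda^3n.
\end{equation}
For $x\in A$ and $y\in B$ define
$$d_i(x)=w_iT_i^*1_B(x),\qquad d'_l(y)=w_lT_l1_A(y),$$
and let $d=\sum d_i$, $d'=\sum d_l'$. Then $Nd(x)$ and $Nd'(y)$ count the incidences with $g\notin S_0$ that involve $x$ and $y$ respectively. Discard the incidences with $g\in S_0$, $d(x)<\lambda$ or $d'(y)<\lambda$. There are at most $(\kappa+2\lambda)nN$ of them.

For each remaining $x$ and $y$, choose indices $i(x)$ and $l(y)$ independently, with probabilities $d_i(x)/d(x)$ and $d'_l(y)/d'(y)$. Call a remaining incidence $(x,y,g)$, $g\in S_j$, \emph{bad} if $\check\sigma_{l(y)}*\sigma_j*\check\sigma_{i(x)}$ has no pin. By \eqref{path}, the expected number of bad incidences is at most
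$$\lambda^{-2}N\sum w_iw_jw_l\langle T_jT_i^*1_B,T_l1_A\rangle\le\lambda nN,$$
where the sum is over triples without a pin. Fix a choice that attains this bound.

Put $x$ in $A_\xi$ if $\xi$ is a source of $\sigma_{i(x)}$, and $y$ in $B_\zeta$ if $\zeta$ is a target of $\sigma_{l(y)}$. Let $S_{\xi,\zeta}$ be the union of the $S_j$ with pin $(\xi,\zeta)$. Every remaining incidence that is not bad lies in some $A_\xi\times B_\zeta\times S_{\xi,\zeta}$. This proves the first assertion.

The bound \eqref{ST} is trivial for $N\le n$, so let $n\le N\le\min(p,n^{1+c})$ and take $r=1$. The exceptional incidences then number $O(n^{4/3}N^{2/3})$. After moving $\xi$ and $\zeta$ to infinity, the elements of $S_{\xi,\zeta}$ become affine maps, each occurring at most twice. Since $N\le p$, (L) gives
$$I(A_\xi,B_\zeta,S_{\xi,\zeta})\ll(|A_\xi||B_\zeta||S_{\xi,\zeta}|)^{2/3}+|A_\xi||B_\zeta|+|S_{\xi,\zeta}|.$$
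We have $\sum|A_\xi|\le2n$, $\sum|B_\zeta|\le2n$ and $\sum|S_{\xi,\zeta}|\le2N$. By H\"older's inequality the total is $O(n^{4/3}N^{2/3}+n^2+N)$, as required. \qed

\section{Proof of Proposition \ref{P3}}

After a change of coordinates over $k$, we may assume $A,B\subset k$. Call $g\in PGL_2(k)$ \emph{rich} if $ga=b$ for at least $j$ pairs $(a,b)\in A\times B$. We show that there are $O(n^6/j^5)$ rich maps whenever
$$C\max(1,n^{4/3}p^{-1/3})\le j\le n.$$
Dyadic summation then gives $I(A,B,S)\ll j_0N+n^6/j_0^4$ for every $j_0$ above the lower limit, and optimising $j_0$ proves the proposition.

Put $d=\lceil6n^2/j\rceil$ and $s=\lfloor j/4\rfloor$, so that $j\le d\le d^2/s<p$. Let $\Pi_{a,b}\subset\PP^3$ be the plane of matrices $g$ for which $g(a,1)^t$ is a multiple of $(b,1)^t$. Three of these planes through an invertible matrix have no other common point. Since
$$(\lfloor j/2\rfloor+1)\binom{d+3}3>n^2\binom{d+2}2,$$
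there is a nonzero polynomial $F(g;x)$, homogeneous of degree $d$ in $g$ and of degree at most $j/2$ in $x$, such that $F(\cdot\,;a)$ vanishes on $\Pi_{a,b}$ for every $(a,b)\in A\times B$. Replace $F$ by its squarefree part. This preserves the vanishing and does not raise the degrees.

Let $g$ be rich and let $v$ be a variable column vector. The polynomial $F(g+v(1,-x);x)$ vanishes identically in $v$ for $j$ values of $x$. Its part of degree $i$ in $v$ has degree at most $j/2+i$ in $x$, so this part is zero for $i<j/2$.

Now regard $x$ as a transcendental over $k$. Use the affine coordinates $(y,v_1,v_2)$ on $\PP^3$ given by $g(x,1)^t=(y,1)^t$ and $g(1,0)^t=(v_1,v_2)^t$. By Gauss's lemma, $F$ becomes a squarefree polynomial $f(y,v)$ over $k(x)$, of degree at most $d$. The rich maps become points $q=(y_q,v_q)$ with distinct $y_q$, and $f(y_q,\cdot)$ vanishes to order at least $2s$ at $v_q$. Remove from $f$ its factors that depend only on $y$, at the cost of at most $d$ points $q$.

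Over $\overline{k(x)}$, let $Z$ be the common zero set of the $v$-derivatives of $f$ of order at most $s$. It contains all remaining points $q$. Let $\partial$ be a general $k$-linear combination of $\partial_{v_1}$ and $\partial_{v_2}$. Since $d<p$, the polynomials $f$ and $\partial f$ are coprime. So $\dim Z\le1$, and we may also assume that $\partial$ is not tangent to any curve of $Z$ at a general point.

The derivatives defining $Z$ lie in the ideal $(y-y_q)+(v-v_q)^s$, whose colength is at least $s^2/2$. Apply B\'ezout's theorem to three general linear combinations of them. It shows that at most $2d^3/s^2$ of the $q$ are isolated points of $Z$.

Let $\Gamma\subset Z$ be an irreducible curve, with prime ideal $\mathfrak p$. Let $m_\Gamma$ be the colength of $(f,\partial f)$ in its local ring. By B\'ezout's theorem, $\sum m_\Gamma\deg\Gamma\le d^2$. Choose $h\in\mathfrak p$ with $\partial h\notin\mathfrak p$. In the local ring, the ideals
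$$I_i=\{\phi:\ \partial^l\phi\in\mathfrak p\text{ for }0\le l<i\}\qquad(0\le i\le s)$$
decrease strictly, because $h^i\in I_i\setminus I_{i+1}$. As $f,\partial f\in I_s$, we get $m_\Gamma\ge s$. Hence $\sum\deg\Gamma\le d^2/s<p$. In particular, the curves on which $y$ is constant contain at most $d^2/s$ points $q$ in all.

On any other $\Gamma$, the function $y$ has degree less than $p$ and is therefore separable. Near a general point, $\Gamma$ is then a formal graph $v=v(y)$. Taylor expansion in $v$ shows that $f$ and $\partial f$ vanish to order $s$ along $\Gamma$. So $m_\Gamma\ge s^2/2$, and these curves have total degree at most $2d^2/s^2$. Each $q\in\Gamma$ lies on at least $j-2$ of the planes $\Pi_{a,b}$ that do not contain $\Gamma$. Thus $\Gamma$ contains at most $n^2\deg\Gamma/(j-2)$ points $q$.

Altogether, the number of rich maps is
$$O\big(d+d^3/j^2+d^2/j+n^2d^2/j^3\big)=O(n^6/j^5).\eqno\qed$$

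\section{Proof of Proposition \ref{P4}}

(a) Let $L$ be large and $q=\lceil200L^{\ve/(2-2\ve)}\rceil$, so that $2q^2\le L$. For $p$ very large, put
$$u_i=\begin{pmatrix}i&-1\\1&0\end{pmatrix},\qquad S=\Big\{u_j\begin{pmatrix}1&t\\0&1\end{pmatrix}u_i^{-1}:\ 1\le i,j\le q,\ 1\le t\le L\Big\}.$$
The part with given $i,j$ lies in $\Sigma_{i,j}$ and meets any other Borel coset at most once. Hence $q^2L/2\le N\le q^2L$ and $M\le L+q^2$. It follows that $|S\cap gH|\le90L<N^{1-\ve}$ and $q\asymp N^{\ve/2}$.

Let $m=\lfloor N^r/(4q)\rfloor\ge L$. Take $A\subset\F_p$ of size $2qm$ containing all the sets $u_i\{1,\dots,2m\}$. Then \eqref{hyp} holds, $|A|\asymp N^r$, and $I(A,A,S)\ge mN=|A|N/(2q)$.

(b) By the Golod--Shafarevich theorem, there are an odd prime $\ell$ and totally real fields $F$, of degree $D\to\infty$ and discriminant $d_F\le C^D$, in which $\ell$ splits completely (see \cite{Sc,A}). Let $\mathcal O$ be a maximal order in the totally definite quaternion algebra $\mathcal B=(-1,-1)_F$. Let $\Gamma$ be the image of $\mathcal O[1/\ell]^\times$ in $\mathcal B^\times/F^\times\subset PGL_2(\overline{\mathbb Q})$. It acts on the vertices of a product of $D$ Bruhat--Tits trees of degree $\ell+1$. The stabilisers are finite, and the number of orbits is at most the class number $h$ of $\mathcal O$.

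A finite subgroup of $\mathcal B^\times/F^\times$ has order $O(D^2)$. Indeed, it is cyclic, dihedral or of order at most $60$, and an element of order $e$ forces $\varphi(e)\le2D$. By Eichler's formula \cite[26.1.5]{V}, the mass of $\mathcal O$ is
$$2(2\pi)^{-2D}\zeta_F(2)\,d_F^{3/2}h_F\prod_{\mathfrak p}(\mathrm N\mathfrak p-1),$$
where the product is over the primes ramified in $\mathcal B$, all of which divide $2$. Minkowski's bound gives $h_F\le C^D$. Hence $h\le C^D$.

Let $R$ be a large integer, and let $D$ be large in terms of $R$. Distances between vertices are vectors in $\mathbb Z^D$, and we put $\mathbf d=(2R,\dots,2R)$. Fix a vertex $o$. Let $\mathcal V$ consist of the vertices whose distance from $o$ lies in $[0,4R)^D$ and has coordinate sum $2RD$. Then $|\mathcal V|\le(8R)^D\ell^{2RD}$.

There are at least $(2R-1)^D/(2RD)\ge R^D$ integer vectors with entries in $(-R,R)$ and sum zero, since zero is the most frequent sum. Let $a,b$ be two such vectors. Consider the pairs $(v,v')$ for which, in the $i$th tree, $o,v,v'$ span a tripod with legs $R+a_i$, $R+b_i$, $R-b_i$. There are at least $2^{-D}\ell^{3RD}$ of them. They lie in $\mathcal V^2$ and are at distance $\mathbf d$.

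Letting $a,b$ vary and applying the pigeonhole principle, we find vertices $o_1,o_2$ such that at least $(R^2/C)^D\ell^{3RD}$ of these pairs lie in $\Gamma o_1\times\Gamma o_2$. Take $o_1=o_2$ if the two orbits coincide. For $v\in\mathcal V\cap\Gamma o_i$, choose $\gamma_v\in\Gamma$ with $\gamma_vo_i=v$. Let $E$ be the set of the $\gamma_v^{-1}$, and put
$$S=\{g\in\Gamma:\ \mathrm{dist}(go_1,o_2)=\mathbf d\}.$$
Then $N\le C^D\ell^{2RD}$. Each of our pairs gives an element $\gamma_{v'}^{-1}\gamma_v\in S$ that carries $\gamma_v^{-1}$ to $\gamma_{v'}^{-1}$. Choose $x_0\in\mathbb Q$ so that the points $\gamma x_0$, $\gamma\in E$, are finite and distinct, and let $A=Ex_0$. Thus
$$|A|\le(8R)^D\ell^{2RD},\qquad I(A,A,S)\ge(R^2/C)^D\ell^{3RD}.$$

It remains to bound $M$. The elements of $\mathcal B$ with a given eigenvector form a proper subalgebra of a division algebra, hence a field of degree at most $2$ over $F$. So in each tree, the stabiliser $H\subset\Gamma$ of a point of $\PP^1(\overline{\mathbb Q})$ either acts by translations along an axis or has bounded orbits. The signed translation lengths define a homomorphism $H\to\mathbb Z^D$. Its kernel has bounded orbits, so it is finite.

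For $g\in H$, the condition $gg_0\in S$ leaves at most three values for each translation length. One of them makes the projections of $gg_0o_1$ and $o_2$ to the axis coincide, and otherwise the distance between these projections is prescribed. Therefore $M\ll D^23^D$, and
$$I(A,A,S)\ge(R/C)^D|A|\sqrt{MN}.$$
Fix $R\geq2C$ large. Then $\ell^{RD}\le I(A,A,S)/|A|\le N\le C^D\ell^{2RD}$. This gives $|A|\le N^3$ and $2^D\ge N^c$.

Finally, lift each element of $S$ to $SL_2(\overline{\mathbb Q})$. Reduce modulo a large prime $p$ that splits completely in a number field containing $A$ and all the matrix entries. For all but finitely many such $p$, distinct elements remain distinct and, by elimination theory, $M$ does not increase. \qed

\end{document}
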